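\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\coker}{\operatorname{coker}}

\title{Lines and K-stability of Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

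\begin{abstract}
We bound the stability threshold of a smooth Fano complete intersection from below in terms of its scheme of lines. As a consequence, in every multidegree, a smooth complete intersection of dimension $n\ge 5$ and index $2\le r\le n/2$ is K-stable whenever its scheme of lines is smooth of the expected dimension. For $r\ge 3$ and $n\ge 2r+3$, log canonical singularities suffice.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

All varieties in this paper are defined over $\bC$, unless another field is named.

\section{Introduction}

A folklore conjecture predicts that every smooth Fano complete intersection in projective space is K-stable, apart from linear spaces and quadrics (see \cite{CDG26, XZ26}). It is known for intersections of two quadrics \cite{AGP06}, in a number of low dimensional cases, and in several situations where the index is very small. The latter include hypersurfaces of index one or two \cite{Fuj19, AZ22}, hypersurfaces of dimension $n$ and index at most $n^{1/3}$ \cite{AZ23}, and complete intersections of index one whose dimension is at least ten times their codimension \cite{Zhu20}. See also \cite{Hu26}.

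Recently, Campo, DeVleming and Duarte Guerreiro \cite{CDG26} proved the conjecture for a \emph{general} member of every multidegree. They construct K-stable examples as cyclic covers and then use the openness of K-stability, so their argument does not say which members are general enough.

In this paper we give a geometric answer to this question when the index is at most half of the dimension. Let $X\subset\bP^N$ be a smooth complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_k)$, where $k\ge1$ and all $d_i\ge2$. Its index is $r=N+1-\sum d_i$, and its Fano scheme of lines $F(X)$ has expected dimension $n+r-3$.

\begin{thm}\label{t-smooth}
Assume $n\ge5$ and $2\le r\le n/2$. If $F(X)$ is smooth of the expected dimension, then $X$ is K-stable. In particular, it admits a K\"ahler-Einstein metric.
\end{thm}

There is no restriction on the codimension or on the individual degrees. In a slightly smaller range, $F(X)$ may be singular.

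\begin{thm}\label{t-lc}
Assume $r\ge3$ and $n\ge 2r+3$. If $F(X)$ has the expected dimension and log canonical singularities, then $X$ is K-stable.
\end{thm}

Our third result makes no assumption on $F(X)$. Recall that the lines through a general point of $X$ form a family of dimension $r-2$, and that their normal bundles are nef. We show that a counterexample to the conjecture in small index must contain an equally large cone of lines whose normal bundles are far from nef.

\begin{thm}\label{t-cone}
Assume that $r\ge2$ and that $X$ is not K-stable. Let $a\ge0$ be an integer with $(a+4)r<2(n+1)$. Then some point of $X$ lies on a family of lines of dimension at least $r-2$, each of which has a summand of degree less than $-a$ in its normal bundle.
\end{thm}

All three theorems follow from lower bounds for the stability threshold $\delta(X)$. For an integer $a\ge0$, let $\Sigma_a\subset F(X)$ be the closed set of lines $\ell$ such that $N_{\ell/X}$ has a summand of degree less than $-a$. Thus $\Sigma_0$ consists of the non-free lines, and $\Sigma_1=\emptyset$ if and only if $F(X)$ is smooth of the expected dimension.

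\begin{thm}\label{t-delta}
Assume $r\ge2$. Then $\delta(X)\ge \frac{2(n+1)}{rM}$ in each of the following cases.
\begin{enumerate}
\item $\Sigma_a=\emptyset$, and $M=\max\{a+3,\frac{n+r-1}{r-1}\}$.
\item $F(X)$ is log canonical of the expected dimension, and $M=\max\{4,2+\frac{n}{r-1}\}$.
\item For every $x\in X$, the set of lines in $\Sigma_a$ passing through $x$ is empty or has dimension less than $r-2$, and $M=a+4$.
\end{enumerate}
\end{thm}

For instance, a general $X$ has $\Sigma_1=\emptyset$ by \cite{DM98}, and so satisfies $\delta(X)\ge\frac{2(n+1)}{5r}$.

\begin{rem}
We do not prove the full conjecture. The bounds in Theorem \ref{t-delta} do not give K-stability for complete intersections of large index. In small index, the hypotheses fail for some special members. For example, a line through a generalized Eckardt point of a hypersurface of degree $d$ has $\cO(2-d)$ as a summand of its normal bundle.
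\end{rem}

\begin{rem}
Several ingredients of the proof have earlier sources. Estimating the filtration of a valuation by playing it against a second filtration is the basis of the method of Abban and Zhuang \cite{AZ22}. Our second filtration is the order of vanishing at the generic point of $X$, and the comparison is made through a generalized Wronskian, as in \cite{SV86}. The sections which generate this filtration are Pukhlikov's hypertangent divisors \cite{Puk98}. Lemma \ref{l-res} is a consequence of Cayley's formula for the resultant, and is close to the pullback formula of DeMarco and Rumely \cite{DR07}.
\end{rem}

\subsection{Outline of the proof}
Fix a prime divisor $E$ over $X$. We view the generic point $y$ of $X$ as a point with coordinates in a field $K$ valued by $\ord_E$. The tangent space at $y$ then carries two lattices. One comes from $X$, and the other is spanned by the vector fields that are logarithmic along $E$. The colength of the second in the first is the log discrepancy of $E$.

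Step 1: The leading terms at $y$ of sections of $\cO_X(m)$ can be written down in terms of the equations of the lines through $y$. In Section \ref{s-volume} we bound the determinant of these leading terms in two ways, by the resultant of the equations and by their Jacobian.

Step 2: Logarithmic differentiation does not decrease $\ord_E$. Hence a Wronskian bounds the total vanishing order along $E$ of a basis of $H^0(X,\cO_X(m))$. Together with Step 1, this bounds the expected vanishing order of $E$ (see Theorem \ref{t-S}).

Step 3: The Jacobian at a line measures the torsion in the cohomology of its normal bundle. In Section \ref{s-lines} we bound this torsion by the log discrepancy of $E$, using that logarithmic derivations of $K$ give integral deformations of the line.

\section{Preliminaries}

\noindent{\bf Notation and Conventions:} From now on $X\subset\bP^N$ is a smooth complete intersection defined by forms $F_1,\dots,F_k$ of degrees $d_i\ge2$, and its index satisfies $r\ge2$. We set
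\[
\kappa=\sum_i(d_i-1)=n+1-r,\qquad d=\prod_i d_i,\qquad D=\prod_i d_i!.
\]
We write $R=\bC[x_0,\dots,x_N]/(F_1,\dots,F_k)$, so that $R_m=H^0(X,\cO_X(m))$.

\subsection{The stability threshold}
Let $E$ be a prime divisor over $X$, with log discrepancy $A_X(E)$. For each $m$, choose a basis $(s_i)$ of $R_m$ compatible with the filtration by $\ord_E$. The expected vanishing order of $\cO_X(1)$ along $E$ is
\[
S(E)=\lim_{m\to\infty}\frac{1}{m\dim R_m}\sum_i\ord_E(s_i).
\]
By \cite{FO18, BJ20}, we have $\delta(X)=\inf_E\frac{A_X(E)}{rS(E)}$, and $X$ is K-stable if $\delta(X)>1$.

\subsection{Valued fields}
Let $K\supset\bC$ be a field with a discrete valuation $v\colon K^\times\to\bQ$ which is trivial on $\bC$, and let $O$ be its valuation ring. Lengths of $O$-modules are normalized so that $\len(O/\varphi O)=v(\varphi)$.

Let $V$ be a $K$-vector space with a lattice. For linearly independent $g_1,\dots,g_p\in V$, we denote by $\vol(g_1,\dots,g_p)$ the least valuation of a $p\times p$ minor of their coordinates in a basis of the lattice. Quotients of $V$ carry the image lattice, and spaces of polynomials carry the lattice spanned by the monomials. The following properties are immediate.
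\begin{itemize}
\item[(V1)] $\vol(g_1,\dots,g_p)=\vol(g_1,\dots,g_q)+\vol(\bar g_{q+1},\dots,\bar g_p)$, where the bars denote images in $V/\langle g_1,\dots,g_q\rangle$.
\item[(V2)] If a linear map $\phi$ sends lattice into lattice and the $\phi(g_i)$ are independent, then $\vol(\phi(g_1),\dots,\phi(g_p))\ge\vol(g_1,\dots,g_p)$.
\item[(V3)] If the $g_i$ lie in the lattice, then $\vol(g_1,\dots,g_p)\ge\vol(g_1,\dots,g_q)\ge0$ for $q\le p$.
\end{itemize}

A $\bC$-derivation $\partial$ of $K$ is \emph{logarithmic} if $v(\partial\varphi)\ge v(\varphi)$ for all $\varphi\in K$.

\begin{lem}\label{l-log}
The extension of a logarithmic derivation to a finite extension of valued fields is logarithmic.
\end{lem}

\begin{proof}
A derivation is logarithmic if and only if it preserves both the valuation ring and its maximal ideal. We may pass to completions. As the residue characteristic is zero, it suffices to treat two cases. For an unramified extension, the new valuation ring is \'etale over $O$, so it is preserved, and the uniformizer is unchanged. For an extension $K(\pi)$ with $\pi^e=\varpi$ a uniformizer, the new valuation ring is $O[\pi]$ and $\partial\pi/\pi=\partial\varpi/(e\varpi)\in O$.
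\end{proof}

\subsection{Resultants}
Let $g_1,\dots,g_q\in K[x_1,\dots,x_q]$ be forms of degrees $h_1,\dots,h_q$ with nonzero resultant. Assume that $g_1,\dots,g_l$ have complex coefficients, where $0\le l<q$, and set $Q=\bC[x]/(g_1,\dots,g_l)$. Let $\cB$ be a set of forms giving a basis of $K[x]/(g_1,\dots,g_q)$. The products $b\prod_{i>l}g_i^{\beta_i}$ of degree $m$, with $b\in\cB$, form a basis of $Q_m\otimes K$. Let $\Delta_m$ be the valuation of its determinant with respect to a $\bC$-basis of $Q_m$.

\begin{lem}\label{l-res}
We have
\[
\Delta_m=\frac{v(\Res(g_1,\dots,g_q))}{\prod_{i>l}h_i}\cdot\frac{m^{q-l}}{(q-l)!}+O(m^{q-l-1}).
\]
\end{lem}

\begin{proof}
First let $l=0$. For $m\gg0$, the degree $m$ part of the Koszul complex of $g_1,\dots,g_q$ is exact. By Cayley's formula \cite[Chapter 13 and Appendix A]{GKZ94}, its determinant in the monomial bases is the resultant. In the bases formed by the $bg^\beta$, its differentials have entries $0$ and $\pm1$, so its determinant has valuation zero. Comparing the two gives
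\begin{equation}\label{e-cayley}
\sum_{I\subset\{l+1,\dots,q\}}(-1)^{|I|}\Delta_{m-\sum_{i\in I}h_i}=v(\Res(g_1,\dots,g_q))\qquad(m\gg0).
\end{equation}
The sign here is universal, and is checked by rescaling one of the $g_i$.

For general $l$, filter $K[x]$ by the powers of the ideal $(g_1,\dots,g_l)$. This filtration is defined over $\bC$, and its graded ring is a polynomial ring over $Q\otimes K$. Hence the series $\sum_m\Delta_mz^m$ is $\prod_{i\le l}(1-z^{h_i})$ times the corresponding series for $l=0$. So \eqref{e-cayley} holds for all $l$, and the lemma follows by solving this recurrence.
\end{proof}

\section{Volumes of leading terms}\label{s-volume}

In the rest of the paper we fix a prime divisor $E$ over $X$, and write $v=\ord_E$, $A=A_X(E)$ and $S=S(E)$. Let $K_0=\bC(X)$, with valuation ring $O_0$.

\subsection{Lines through the generic point}
After renumbering the coordinates, we may assume that $y_i=x_i/x_0\in O_0$ for all $i$. Then $y=(1:y_1:\dots:y_N)$ is an $O_0$-point of $X$. Set $u=x_0$ and $t_i=x_i-y_ix_0$, and expand
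\[
F_i=\sum_{j=1}^{d_i}u^{d_i-j}F_{ij}(t_1,\dots,t_N),
\]
where $F_{ij}\in O_0[t]$ is a form of degree $j$. Since $X$ is smooth, the linear forms $F_{i1}$ define a surjection $O_0^N\to O_0^k$. Its kernel $T_0$ is a lattice in the tangent space $T$ of $X$ at $y$.

Let $f_1,\dots,f_\kappa$ be the restrictions to $T$ of the $F_{ij}$ with $j\ge2$, and let $h_\alpha=\deg f_\alpha\ge2$. We have
\begin{equation}\label{e-degrees}
\prod_\alpha h_\alpha=D\qquad\text{and}\qquad\prod_\alpha(h_\alpha-1)=D/d.
\end{equation}
The $f_\alpha$ define the scheme $Z\subset\bP(T)$ of lines in $X$ through $y$. All lines through the generic point are free \cite[II.3.11]{Kol96}. Therefore $Z$ is a smooth complete intersection of dimension $r-2$ and degree $D$.

\subsection{Generic bases of a lattice}\label{ss-generic}
Let $\Lambda\subset T_0$ be an $O_0$-lattice with basis $\lambda_1,\dots,\lambda_n$. Adjoin indeterminates $w_{ij}$ to $K_0$, extend $v$ by the Gauss valuation, and set
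\[
e_i=\sum_{j=1}^nw_{ij}\lambda_j\qquad(0\le i\le n-1).
\]
Let $\xi_0,\dots,\xi_{n-1}$ be the dual coordinates on $T$. We put
\[
\Pi=\langle e_1,\dots,e_\kappa\rangle,\qquad \Pi^+=\langle e_0,\dots,e_\kappa\rangle,\qquad
c(\Lambda)=\frac1D\,v\bigl(\Res(f_1|_\Pi,\dots,f_\kappa|_\Pi)\bigr).
\]
The resultant is taken in the variables $\xi_1,\dots,\xi_\kappa$. It is the Chow form of $Z$ evaluated at $(e_1,\dots,e_\kappa)$, and it is nonzero because $\Pi$ is generic. Similarly, $Z\cap\bP(\Pi^+)$ consists of $D$ reduced points. We represent them by vectors
\[
p=e_0+p_1e_1+\dots+p_\kappa e_\kappa.
\]
Let $K$ be a finite extension of $K_0(w)$ containing all the $p_i$. Fix an extension of $v$ to $K$, with valuation ring $O$. We keep the names $T$, $T_0$ and $\Lambda$ after extending scalars. The $e_i$ form an $O$-basis of $\Lambda$, so the $f_\alpha$ lie in $O[\xi]$.

\begin{lem}\label{l-integral}
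Each of the $D$ vectors $p$ lies in $\Lambda$.
\end{lem}

\begin{proof}
By the definition of the Gauss valuation, the valuation of the Chow form on $\kappa$-tuples of vectors in $\Lambda$ is smallest at $(e_1,\dots,e_\kappa)$. Let $b_1,\dots,b_\kappa\in O$. By the Poisson formula, replacing each $e_i$ by $e_i+b_ie_0$ multiplies the Chow form by $\prod_p(1-\sum_ib_ip_i)$. So this product lies in $O$ for all such $b_i$. As the residue field is infinite, it has coefficients in $O$ as a polynomial in the $b_i$. Each factor has constant term $1$, so $p_i\in O$ by Gauss's lemma.
\end{proof}

Write $p=\varpi\hat p$, where $\varpi\in O$ and $\hat p$ is a primitive vector of $T_0$. We define
\[
\nu(p)=v(\varpi)\ge0\qquad\text{and}\qquad
\mu(p)=v\Bigl(\det\bigl(df_\alpha(\hat p)(e_i)\bigr)_{1\le\alpha,i\le\kappa}\Bigr)\ge 0.
\]
The determinant is nonzero, since $Z\cap\bP(\Pi^+)$ is reduced. Let $\bar\nu(\Lambda)$ and $\bar\mu(\Lambda)$ be the averages of these numbers over the $D$ vectors $p$.

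\subsection{Two volume estimates}
Fix a set $\cB$ of $D$ monomials in $\xi_1,\dots,\xi_\kappa$ which gives a basis of $K[\xi_1,\dots,\xi_\kappa]/(f|_\Pi)$. In this subsection we work in $P=K[\xi_0,\dots,\xi_\kappa]$ and write $f_\alpha$ for $f_\alpha|_{\Pi^+}$. The products $b\,\xi_0^if^\beta$, with $b\in\cB$, $i\in\bN$ and $\beta\in\bN^\kappa$, form a basis of $P$. We set
\[
V(m)=\vol\Bigl\{b\,\xi_0^if^\beta\ \Big|\ \deg b+i+\sum_\alpha(h_\alpha-1)\beta_\alpha\le m\Bigr\}.
\]

\begin{prop}\label{p-volume}
Write $c$, $\bar\nu$ and $\bar\mu$ for the invariants of $\Lambda$. Then
\[
\limsup_{m\to\infty}\frac{(\kappa+2)!\,V(m)}{d\,m^{\kappa+2}}\le\min\{2c,\ \kappa\bar\nu+\bar\mu\}
\qquad\text{and}\qquad c\le\kappa\bar\nu+\frac{\bar\mu}{2}.
\]
\end{prop}

To prove this, we split $V(m)$ into small pieces. Order $\bN^\kappa$ first by $|\beta|$ and then lexicographically. Let $I_{>\beta}\subset P$ be the ideal generated by the $f^{\beta'}$ with $\beta'>\beta$. It is spanned by the basis elements $b\,\xi_0^if^{\beta'}$ with $\beta'>\beta$. For $j\in\bN$ we define
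\[
g(j,\beta)=\vol\bigl\{b\,\xi_0^{\,j-\deg b}f^\beta\bmod I_{>\beta}\ \big|\ b\in\cB,\ \deg b\le j\bigr\}.
\]

\begin{lem}\label{l-g}
The function $g$ is nonnegative, and it is nondecreasing in each of its $\kappa+1$ variables. Moreover, there are a constant $C$ and numbers $\bar\mu_\alpha\ge0$ with $\sum_\alpha\bar\mu_\alpha=\bar\mu$, such that
\begin{equation}\label{e-linear}
g(j,\beta)\le D\sum_\alpha\beta_\alpha\bigl((h_\alpha-1)\bar\nu+\bar\mu_\alpha\bigr)+C.
\end{equation}
\end{lem}

\begin{proof}
The polynomials $b$, $\xi_0$ and $f_\alpha$ have coefficients in $O$. Multiplication by $\xi_0$ preserves $I_{>\beta}$, and multiplication by $f^{\gamma}$ sends $I_{>\beta}$ into $I_{>\beta+\gamma}$. So the first assertion follows from (V2) and (V3).

For the second, fix one of the vectors $p$. Choose an $O$-basis $\eta_1,\dots,\eta_\kappa$ of the linear forms in $\xi_1,\dots,\xi_\kappa$ such that
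\[
df_\alpha(p)|_\Pi\in c_\alpha\eta_\alpha+\langle\eta_1,\dots,\eta_{\alpha-1}\rangle
\]
for some $c_\alpha\in K^\times$. We have $df_\alpha(p)=\varpi^{h_\alpha-1}df_\alpha(\hat p)$, and $df_\alpha(\hat p)$ is integral on $\Lambda$. Therefore $v(c_\alpha)=(h_\alpha-1)\nu(p)+\mu_\alpha(p)$, where $\mu_\alpha(p)\ge0$ and $\sum_\alpha\mu_\alpha(p)=\mu(p)$.

For $G\in P$, let $\phi_p(G)$ be the coefficient of $\eta^\beta$ in the polynomial $G(p+\sum_{i=1}^\kappa\xi_ie_i)$. By Lemma \ref{l-integral}, this functional takes values in $O$ on the lattice of $P$. It vanishes on $I_{>\beta}$, and
\[
\phi_p(b\,\xi_0^if^\beta)=b(p)\prod_\alpha c_\alpha^{\beta_\alpha}.
\]
The $D\times D$ matrix $(b(p))$ is invertible, because $\cB$ is a basis of the ring of functions on the $D$ points. For $j\ge\max_b\deg b$, we apply (V2) to the map $(\phi_p)_p$. This gives \eqref{e-linear} with $C=v(\det(b(p)))$ and with $\bar\mu_\alpha$ the average of the $\mu_\alpha(p)$. For smaller $j$, it follows by monotonicity.
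\end{proof}

\begin{proof}[Proof of Proposition \ref{p-volume}]
Consider the simplices in $\bR_{\ge0}^{\kappa+1}$ given by
\[
\Gamma(m)=\Bigl\{j+\sum_\alpha(h_\alpha-1)\beta_\alpha\le m\Bigr\}
\qquad\text{and}\qquad
\Gamma'(m)=\Bigl\{j+\sum_\alpha h_\alpha\beta_\alpha\le m\Bigr\}.
\]
Among the basis elements of a given degree $J$, those which appear in $V(m)$ are the ones with $|\beta|\ge J-m$. They form a final segment for our order. So (V1) shows that $V(m)$ is the sum of $g$ over the integral points of $\Gamma(m)$.

In the same way, the sum $U(m)$ of $g$ over the integral points of $\Gamma'(m)$ is the volume of all basis elements of degree at most $m$. Lemma \ref{l-res}, applied to $\xi_0,f_1,\dots,f_\kappa$ and summed over the degrees, gives
\begin{equation}\label{e-U}
U(m)=c\,\frac{m^{\kappa+2}}{(\kappa+2)!}+O(m^{\kappa+1}).
\end{equation}

For positive $a_0,\dots,a_\kappa$, the integral of the $i$-th coordinate over the simplex $\{\sum a_lx_l\le m\}$ equals $m^{\kappa+2}/((\kappa+2)!\,a_i\prod_la_l)$. We sum \eqref{e-linear} over $\Gamma(m)$ and over $\Gamma'(m)$, and use \eqref{e-degrees} and \eqref{e-U}. This yields
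\[
\limsup_{m\to\infty}\frac{(\kappa+2)!\,V(m)}{d\,m^{\kappa+2}}\le\sum_\alpha\frac{(h_\alpha-1)\bar\nu+\bar\mu_\alpha}{h_\alpha-1}\le\kappa\bar\nu+\bar\mu
\]
and
\[
c\le\sum_\alpha\frac{(h_\alpha-1)\bar\nu+\bar\mu_\alpha}{h_\alpha}\le\kappa\bar\nu+\frac{\bar\mu}{2}.
\]

It remains to bound the limit superior by $2c$. Extend $g$ to $\bR_{\ge0}^{\kappa+1}$ by rounding down each variable. The linear map
\[
\Phi(j,\beta)=\Bigl(2j,\ \bigl(\tfrac{2(h_\alpha-1)}{h_\alpha}\beta_\alpha\bigr)_\alpha\Bigr)
\]
sends $\Gamma(m)$ onto $\Gamma'(2m)$ and has determinant $2^{\kappa+1}/d$. Since $h_\alpha\ge2$, it does not decrease any coordinate. Thus $g\le g\circ\Phi$ by Lemma \ref{l-g}. With $m'=m+\sum_\alpha h_\alpha$, we obtain
\[
V(m)\le\int_{\Gamma(m')}g\le\int_{\Gamma(m')}g\circ\Phi=\frac{d}{2^{\kappa+1}}\int_{\Gamma'(2m')}g\le\frac{d}{2^{\kappa+1}}\,U(2m'),
\]
and we conclude by \eqref{e-U}.
\end{proof}

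\section{The Wronskian estimate}\label{s-wronskian}

Choose a smooth birational model of $X$ on which $E$ is a divisor. Near the generic point of $E$, choose \'etale coordinates $\tau_1,\dots,\tau_n$ with $E=\{\tau_1=0\}$. The derivations
\[
\partial_1=\tau_1\frac{\partial}{\partial\tau_1}\qquad\text{and}\qquad\partial_j=\frac{\partial}{\partial\tau_j}\quad(j\ge2)
\]
of $K_0$ are logarithmic. Let $\Lambda_E\subset T_0$ be the lattice with basis $\lambda_j=(\partial_jy_1,\dots,\partial_jy_N)$. The Jacobian of the model over $X$ vanishes to order $A-1$ along $E$, so
\[
\len(T_0/\Lambda_E)=A.
\]

\begin{thm}\label{t-S}
We have
\[
(n+1)S\le A+c(\Lambda_E)\qquad\text{and}\qquad(n+1)S\le A+\frac{\kappa\bar\nu(\Lambda_E)+\bar\mu(\Lambda_E)}{2}.
\]
\end{thm}

\begin{proof}
We use the notation of Section \ref{s-volume} for $\Lambda=\Lambda_E$, and write $\xi'=(\xi_{\kappa+1},\dots,\xi_{n-1})$. This list has $r-2$ entries.

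We first define Taylor expansions. For $\varphi\in K_0$, consider the power series
\[
\varphi\bigl(\tau_1(1+\zeta_1),\tau_2+\zeta_2,\dots,\tau_n+\zeta_n\bigr),\qquad\text{where }\zeta_j=\sum_iw_{ij}\xi_i.
\]
Its coefficients in the variables $\zeta$ are obtained from $\varphi$ by applying polynomials in the $\partial_j$ with rational coefficients. So all its coefficients in the variables $\xi$ have valuation at least $v(\varphi)$. We apply this to $s/u^m$ for $s\in R_m$, and extend $K$-linearly. The result is a ring homomorphism $\theta\colon R\otimes K\to K[[\xi]]$. It satisfies $\theta(u)=1$, and $\theta(t_1,\dots,t_N)$ equals $\sum_i\xi_ie_i$ up to terms of order at least two.

Next we choose a basis of $R_m\otimes K$. Extend the $\xi_i$ to linear forms in $t$. If $f_\alpha$ is the restriction of $F_{ij}$, let
\[
z_\alpha=-\sum_{l=1}^{j-1}u^{j-1-l}F_{il},
\]
which is a form of degree $h_\alpha-1$. Since $\theta(F_i)=0$, the leading form of $\theta(z_\alpha)$ is $f_\alpha$. Consider the $N+1$ forms
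\[
F_1,\dots,F_k,\quad u,\quad\xi_0,\quad\xi',\quad z_1,\dots,z_\kappa.
\]
Modulo $u$, the $F_i$ and the $z_\alpha$ become the forms $\pm F_{ij}$ for $1\le j\le d_i$. So in the coordinates $(u,F_{11},\dots,F_{k1},\xi_0,\dots,\xi_{n-1})$, the resultant of our $N+1$ forms is $\pm\Res(f|_\Pi)$. The determinant of these coordinates with respect to $x_0,\dots,x_N$ has valuation $-\len(T_0/\Lambda_E)=-A$. The product of the degrees of the forms is $D$. Hence their resultant in the coordinates $x$ has valuation $D(c-A)$.

By Lemma \ref{l-res} and \eqref{e-degrees}, the products
\begin{equation}\label{e-basis}
u^l\,b\,\xi_0^i\,\xi'^{\gamma}z^\beta\qquad(b\in\cB)
\end{equation}
of degree $m$ form a basis of $R_m\otimes K$, whose determinant with respect to any $\bC$-basis of $R_m$ has valuation
\begin{equation}\label{e-Delta}
\Delta_m=(c-A)\frac{d\,m^{n+1}}{(n+1)!}+O(m^n).
\end{equation}

We now choose a minor of the matrix of Taylor coefficients of this basis. The leading form of the series attached to \eqref{e-basis} is $b\,\xi_0^i\,\xi'^\gamma f^\beta$. Group the basis into blocks according to $\gamma$ and to the degree $J$ of $b\,\xi_0^if^\beta$. For each block, choose monomials of degree $J$ in $\xi_0,\dots,\xi_\kappa$ whose minor computes the volume of the corresponding forms $b\,\xi_0^if^\beta|_{\Pi^+}$, and multiply them by $\xi'^\gamma$. Altogether we get $\dim R_m$ distinct monomials. If the blocks are ordered by $J+|\gamma|$ and then by $|\gamma|$, the matrix of the coefficients of these monomials is block triangular. So its determinant has valuation
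\[
\sum_{\gamma\in\bN^{r-2},\ |\gamma|\le m}V(m-|\gamma|).
\]

On the other hand, let $(s_i)$ be a basis of $R_m$ compatible with $v$. The same minor for the series $\theta(s_i)$ has valuation at least $\sum_iv(s_i)$. Therefore
\[
\sum_iv(s_i)+\Delta_m\le\sum_{|\gamma|\le m}V(m-|\gamma|).
\]
We divide by $d\,m^{n+1}/(n+1)!$ and let $m\to\infty$. As $(\kappa+2)+(r-2)=n+1$, Proposition \ref{p-volume} and \eqref{e-Delta} give
\[
(n+1)S+c-A\le\min\{2c,\ \kappa\bar\nu+\bar\mu\}.
\]
Bounding the minimum by its first entry gives the first inequality of the theorem. Bounding it by the average of its two entries gives the second.
\end{proof}

\section{Deformations of lines}\label{s-lines}

In this section we bound $\nu(p)$ and $\mu(p)$, and then prove the main results. Let $\Lambda\subset T_0$ be any lattice, and let $p=\varpi\hat p$ be one of the vectors attached to it in Section \ref{ss-generic}.

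We extend $\partial_1,\dots,\partial_n$ to $K$ so that they kill the $w_{ij}$. For $j\in\{0,\kappa+1,\dots,n-1\}$, we also consider the $K_0$-derivation
\[
\partial'_j=\sum_lw_{jl}\frac{\partial}{\partial w_{0l}}.
\]
There are $r-1$ of these. All the $\partial_j$ and $\partial_j'$ are logarithmic on $K$, by Lemma \ref{l-log}. We have $\partial'_je_0=e_j$ and $\partial'_je_i=0$ for $i\ne0$. Differentiating $f_\alpha(p)=0$, we find
\begin{equation}\label{e-vertical}
\partial'_jp\in e_j+\Pi\qquad\text{and}\qquad df_\alpha(p)(\partial'_jp)=0\quad\text{for all }\alpha.
\end{equation}
These conditions determine $\partial_j'p$. In particular, $\partial'_0p=p$ by Euler's identity.

Let $T_p\subset T_0$ be the kernel of $df(\hat p)\colon T_0\to O^\kappa$, and set
\[
\rho(p)=\len\bigl(T_0/(T_p+Oe_1+\dots+Oe_\kappa)\bigr),\qquad
\chi(p)=\len\coker df(\hat p).
\]
It follows from the definitions that
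\begin{equation}\label{e-mu}
\mu(p)=\rho(p)+\chi(p).
\end{equation}

\begin{lem}\label{l-rho}
We have $\rho(p)+(r-1)\nu(p)\le\len(T_0/\Lambda)$.
\end{lem}

\begin{proof}
Since $\partial'_j$ is logarithmic, $\partial'_jp\in\varpi T_0$. So by \eqref{e-vertical}, the $r-1$ vectors $\varpi^{-1}\partial'_jp$ lie in $T_p$. Together with $e_1,\dots,e_\kappa$, they span a sublattice of $T_0$ of colength $\len(T_0/\Lambda)-(r-1)\nu(p)$.
\end{proof}

\subsection{Normal bundles}
Let $\ell\subset X_O$ be the line through $y$ with direction $\hat p$, and let $\bar\ell$ be its special fiber.

\begin{prop}\label{p-normal}
If $\bar\ell\notin\Sigma_a$, then $\chi(p)\le a\cdot\len\bigl(T_0/(T_p+\Lambda_E)\bigr)$.
\end{prop}

\begin{proof}
The normal bundle $\cN$ of $\ell\cong\bP^1_O$ in $X_O$ fits in the exact sequence
\[
0\to\cN\to(O^N/O\hat p)\otimes\cO_\ell(1)\to\bigoplus_i\cO_\ell(d_i)\to0.
\]
At the point $y+\sigma\hat p$, the second map is given by the linear forms $\sum_j\sigma^{j-1}dF_{ij}(\hat p)$. Twisting by $\cO_\ell(-1)$ and taking cohomology, we get
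\[
H^0(\cN(-1))=T_p/O\hat p\qquad\text{and}\qquad H^1(\cN(-1))=\coker df(\hat p).
\]
Let $q_j=\len H^1(\cN(j))$. Then $q_{-1}=\chi(p)$. Our assumption says that $H^1(\bar\ell,\cN(a-1))=0$, so $q_{a-1}=0$ by base change and Nakayama's lemma.

The fiber of $\cN$ along $y$ is $T_0/O\hat p$. Restriction to $y$ shows that
\[
q_{j-1}-q_j=\len\coker\bigl(H^0(\cN(j))\to T_0/O\hat p\bigr)\qquad(j\ge0).
\]
The image of this map increases with $j$, as one sees by multiplying sections by $u$. In particular it contains $T_p/O\hat p$.

We claim that it also contains the image of $\Lambda_E$. Indeed, applying $\partial_l$ to the identities $F_i(y+\sigma\hat p)=0$ shows that $\partial_ly+\sigma\,\partial_l\hat p$ is a section of $\cN$ over $K$. Since $\partial_l$ is logarithmic, this section is defined over $O$. Its value at $y$ is the $l$-th basis vector of $\Lambda_E$, which proves the claim.

Thus $q_{j-1}-q_j\le\len(T_0/(T_p+\Lambda_E))$ for all $j\ge0$, and we sum over $0\le j\le a-1$.
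\end{proof}

\subsection{Log canonical singularities}

\begin{prop}\label{p-lc}
Assume that $F(X)$ is log canonical of the expected dimension, and that $\Lambda=\Lambda_E$. Then $\mu(p)+(r-1)\nu(p)\le2A$.
\end{prop}

\begin{proof}
Let $\cU\subset\bP(T_X)$ be the scheme of pointed lines. It is a $\bP^1$-bundle over $F(X)$, so it is log canonical of dimension $n+r-2$.

Trivialize $T_X$ near the center of $v$. Let $\zeta_1,\dots,\zeta_n$ be the resulting coordinates on its fibers, and let $\omega_X$ be a local generator of the canonical bundle of $X$. The forms $f_\alpha$ are regular functions on the total space of $T_X$ over this open set, and they cut out the cone over $\cU$ as a complete intersection. Let $\Omega$ be the Poincar\'e residue on this cone, so that
\begin{equation}\label{e-residue}
\Omega\wedge df_1\wedge\dots\wedge df_\kappa=\omega_X\wedge d\zeta_1\wedge\dots\wedge d\zeta_n.
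\end{equation}
We may assume $v(\zeta_1(p))=\nu(p)$. Contract $\Omega$ with the Euler vector field, and divide by $\zeta_1^{\,n-\sum h_\alpha}$. The result descends to a generator $\omega$ of the dualizing sheaf of $\cU$ on the chart $\zeta_1\ne0$. This chart contains the $O$-point $(y,[\hat p])$.

Applying the $\partial_j$ and $\partial'_j$ to the $K$-point $(y,p)$ gives $n+r-1$ tangent vectors to the cone. We evaluate \eqref{e-residue} on these vectors together with the vertical vectors $e_1,\dots,e_\kappa$. By \eqref{e-vertical}, the right hand side has valuation $2A$. The determinant of the $df_\alpha(p)(e_i)$ has valuation $\mu(p)+\sum_\alpha(h_\alpha-1)\nu(p)$. Moreover, $\partial'_0$ gives the Euler vector. So the value of $\omega$ on the remaining $n+r-2$ derivations has valuation
\[
2A-\mu(p)-\sum_\alpha(h_\alpha-1)\nu(p)-\Bigl(n-\sum_\alpha h_\alpha\Bigr)\nu(p)=2A-\mu(p)-(r-1)\nu(p).
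\]

It remains to see that this number is nonnegative. Take a log resolution of $\cU$ which is an isomorphism over the smooth locus. The $K$-point $(y,[\hat p])$ lies in the smooth locus, because the corresponding line is free. So our $O$-point lifts to the resolution. Since $\cU$ is log canonical, near the image of this lift we can write
\[
\omega=\varphi\,\frac{d\psi_1}{\psi_1}\wedge\dots\wedge\frac{d\psi_l}{\psi_l}\wedge d\psi_{l+1}\wedge\dots\wedge d\psi_{n+r-2},
\]
where $\varphi$ and the $\psi_i$ are regular, and $\psi_1,\dots,\psi_l$ define exceptional divisors. Such a form takes values in $O$ on logarithmic derivations.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t-delta}]
In each case we need to show that $2(n+1)S\le MA$.

(1) Take $\Lambda=\Lambda_E$. Since $e_1,\dots,e_\kappa\in\Lambda_E$, Proposition \ref{p-normal} gives $\chi(p)\le a\rho(p)$. By \eqref{e-mu} and Lemma \ref{l-rho},
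\[
\kappa\nu(p)+\mu(p)\le\kappa\nu(p)+(a+1)\rho(p)\le\max\Bigl\{a+1,\frac{\kappa}{r-1}\Bigr\}A.
\]
We average over $p$ and apply the second inequality of Theorem \ref{t-S}, noting that $2+\frac{\kappa}{r-1}=\frac{n+r-1}{r-1}$.

(2) Take $\Lambda=\Lambda_E$ again. Lemma \ref{l-rho} gives $0\le\nu(p)\le A/(r-1)$. By Proposition \ref{p-lc},
\[
\kappa\nu(p)+\mu(p)\le2A+(\kappa-r+1)\nu(p)\le\max\Bigl\{2,\frac{n}{r-1}\Bigr\}A,
\]
and we conclude as before.

(3) This time take $\Lambda=T_0$. Then $\rho(p)=\nu(p)=0$ by Lemma \ref{l-rho}. Let $\bar y$ be the reduction of $y$, which is a point of $X$ over the residue field $\bC(E)$ of $O_0$. By upper semicontinuity of fiber dimension, the directions of the lines in $\Sigma_a$ through $\bar y$ form a closed subset of $\bP^{n-1}_{\bC(E)}$ which is empty or has dimension less than $r-2=n-1-\kappa$. The residues of the $w_{ij}$ are algebraically independent over $\bC(E)$. So the reduction of $\bP(\Pi^+)$ is a generic $\kappa$-plane, and it misses this subset. Hence $\bar\ell\notin\Sigma_a$ for every $p$.

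Proposition \ref{p-normal} now gives $\mu(p)=\chi(p)\le aA$. By the last inequality of Proposition \ref{p-volume}, we get $c(T_0)\le aA/2$.

Finally we compare $T_0$ with $\Lambda_E$. The Chow form of $Z$ has degree $D$ in the Pl\"ucker coordinates. Choose bases of the two lattices which differ by a diagonal matrix. Passing from one to the other multiplies each Pl\"ucker coordinate by an element of valuation between $0$ and $A$. So it multiplies each coefficient of the Chow form by an element of valuation at most $DA$, and $c(\Lambda_E)\le c(T_0)+A$. The first inequality of Theorem \ref{t-S} yields $(n+1)S\le2A+aA/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-smooth}]
We have $\Sigma_1=\emptyset$. If $r=2$, then Theorem \ref{t-delta}(3) gives $\delta(X)\ge(n+1)/5>1$. If $r\ge3$, we use Theorem \ref{t-delta}(1). Here $4r<2(n+1)$ by assumption, and
\[
r\cdot\frac{n+r-1}{r-1}=2r+\frac{r\kappa}{r-1}<2r+2\kappa=2(n+1).
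\]
So $\delta(X)>1$ in this case as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-lc}]
We use Theorem \ref{t-delta}(2). Again $4r<2(n+1)$. For $r\ge3$, the inequality $r(2+\frac{n}{r-1})<2(n+1)$ is equivalent to $n>2r+\frac{2}{r-2}$, which holds when $n\ge2r+3$. Therefore $\delta(X)>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-cone}]
If there were no such family, then Theorem \ref{t-delta}(3) would give $\delta(X)\ge\frac{2(n+1)}{(a+4)r}>1$, and $X$ would be K-stable.
\end{proof}

\end{document}
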